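\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathfrak H}
\newcommand{\D}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\diag}{\operatorname{diag}}

\title{Holomorphic isometries and non-homogeneous domains\\with K\"ahler--Einstein Bergman metrics}
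\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To every holomorphic isometry from a complex unit ball into a Siegel upper half-space we attach a bounded pseudoconvex domain whose Bergman metric is complete and K\"ahler--Einstein. When the source is the disk, the domain determines the isometry up to congruence, and it is homogeneous only if the isometry is totally geodesic. This disproves, in every dimension $n\geq4$, Yau's conjecture that a bounded pseudoconvex domain with a complete K\"ahler--Einstein Bergman metric is homogeneous. The counterexamples have continuous moduli, and some of them have convex realizations with rational Bergman kernels.
\end{abstract}

\section{Introduction}\label{sec:intro}

Calabi \cite{Ca} showed that germs of holomorphic isometries into complex space forms are rigid and can be continued analytically. Prompted by work of Clozel--Ullmo \cite{CU} on modular correspondences, Mok \cite{Mok2012} developed a parallel theory for Bergman metrics. He proved that a germ of holomorphic isometry between bounded symmetric domains, up to a constant factor, is algebraic and extends to a proper embedding. It is totally geodesic if the source is irreducible of rank at least two.

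A source of rank one admits other isometries. The first examples were Mok's root maps from the disk into polydisks \cite{Mok2012}, studied further by Ng \cite{Ng}. Isometries from balls into irreducible domains of higher rank were then constructed and analyzed in \cite{Mok2016,CM1,UWZ,XY,ChY}. Recently Xiao \cite{Xiao} and, for a ball source, Yuan--Zhang \cite{YZ} proved that each nonconstant component of an isometry into a product is again an isometry, provided that the source is irreducible of dimension at least two. Xiao's theorem also allows negative conformal factors under a noncancellation condition. The root maps show that the disk has to be excluded. In this paper we use these exceptional isometries to answer a question about the Bergman metric itself.

By Cheng--Yau \cite{CY} and Mok--Yau \cite{MY}, a bounded pseudoconvex domain carries a unique complete K\"ahler--Einstein metric with Einstein constant $-1$. On a bounded homogeneous domain this metric is the Bergman metric, and Yau \cite{Yau} asked for which domains the two agree. For smoothly bounded strongly pseudoconvex domains, Cheng \cite{Che} predicted that only the ball occurs. This was proved in dimension two by Fu--Wong \cite{FW} and Nemirovski--Shafikov \cite{NS}, and in all dimensions by Huang--Xiao \cite{HX}. The same conclusion was obtained by Savale--Xiao \cite{SX} for pseudoconvex domains of finite type in $\C^2$, and by Hsiao--Huang--Li \cite{HHL} for pseudoconvex domains with real analytic boundary. All of these results are cases of the following conjecture.

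\begin{conjecture}[{Yau, \cite[Problem~44]{Yau}}]\label{conj}
Let $\Omega\subseteq\C^n$ be a bounded pseudoconvex domain whose Bergman metric is complete and K\"ahler--Einstein. Then $\Omega$ is homogeneous.
\end{conjecture}

\begin{remark}
We have stated the conjecture in the form used in the later literature; see for instance \cite{HX,SX}. Completeness is needed to exclude trivial examples such as the punctured disk. Explicit complete K\"ahler--Einstein metrics are known on some non-homogeneous Cartan--Hartogs domains \cite{WYZR}, and suitable multiples of them are induced from $\C\mathbb P^\infty$ \cite{LZ}. To our knowledge, no non-homogeneous domain was known on which the complete K\"ahler--Einstein metric is the Bergman metric.
\end{remark}

We call a K\"ahler manifold \emph{locally homogeneous} if any two points have holomorphically isometric pointed neighborhoods. The Bergman metric of a homogeneous domain has this property. We write $\Delta=\B^1$ for the unit disk.

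\begin{theorem}\label{thm:main}
Conjecture~\ref{conj} is false in every dimension $n\geq4$. More precisely, there are bounded contractible pseudoconvex domains in $\C^n$ whose Bergman metrics are complete, K\"ahler--Einstein, locally irreducible, and not locally homogeneous. Moreover:
\begin{enumerate}
\item[(i)] One such domain is biholomorphic to a convex domain with rational Bergman kernel.
\item[(ii)] Put $r=\lfloor n/2\rfloor-1$. To each set $E\subseteq\Delta$ of $2r$ points one can attach such a domain $\Omega_E$, so that $\Omega_E$ and $\Omega_{E'}$ are biholomorphic only if an automorphism of $\Delta$ carries $E$ to $E'$. Thus the examples depend on at least $4\lfloor n/2\rfloor-7$ real moduli.
\end{enumerate}
\end{theorem}

The simplest example is the convex domain of all $(s,w_1,w_2,t)\in\C^4$ with
\begin{equation}\label{eq:example}
\re s>0,\qquad \im s>0,\qquad
u:=\im t-\frac{(\im w_1)^2}{\im s}-\frac{(\im w_2)^2}{\re s}>0.
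\end{equation}
It is biholomorphic to a bounded domain, and its Bergman kernel on the diagonal is
\begin{equation}\label{eq:example-kernel}
K=\frac{9}{64\pi^4}\,\frac{|s|^2}{(\re s\,\im s)^3\,u^4}.
\end{equation}
Its Bergman metric is complete and Einstein, while $\frac13\cos^2(\arg s)$ is an eigenvalue of its curvature operator.

Theorem~\ref{thm:main} comes from a general construction. Let $\HH_g$ be the Siegel upper half-space of complex symmetric $g\times g$ matrices with positive definite imaginary part. Put $\rho=1-|z|^2$ on $\B^m$, and let
$$
\omega_{\HH_g}=-i\partial\bar\partial\log\det\im Z,\qquad
\omega_{\B^m}=-i\partial\bar\partial\log\rho .
$$
These are constant multiples of the Bergman forms. A holomorphic map $Z:\B^m\to\HH_g$ is an \emph{isometry with constant $k>0$} if $Z^*\omega_{\HH_g}=k\,\omega_{\B^m}$. Two maps $Z,Z'$ are \emph{congruent} if $Z'=\gamma\circ Z\circ\varphi$ with $\gamma\in\Sp(2g,\R)$ and $\varphi\in\Aut(\B^m)$. For any holomorphic map $Z:\B^m\to\HH_g$, write $Y=\im Z(z)$ and define
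\begin{equation}\label{eq:DZ}
\D_Z:=\{(z,w,t)\in\B^m\times\C^g\times\C:\ u>0\},\qquad
u:=\im t-(\im w)^TY^{-1}\im w .
\end{equation}

\begin{theorem}\label{thm:einstein}
Let $Z:\B^m\to\HH_g$ be a holomorphic isometry. Then $\D_Z$ is biholomorphic to a bounded contractible pseudoconvex domain in $\C^{m+g+1}$. Its Bergman kernel on the diagonal is
\begin{equation}\label{eq:kernel}
K=\frac{C}{\rho^{m+1}\,u^{g+2}\det Y}
\end{equation}
for a constant $C>0$, and its Bergman metric is complete and K\"ahler--Einstein. Furthermore, for every $\lambda\geq0$, the reproducing kernel of the Bergman space with weight $K^{-\lambda}$ is a constant multiple of $K^{1+\lambda}$.
\end{theorem}

\begin{theorem}\label{thm:torelli}
Let $Z,Z':\Delta\to\HH_g$, $g\geq2$, be holomorphic isometries.
\begin{enumerate}
\item[(i)] The Bergman metric of $\D_Z$ is locally irreducible. It is locally homogeneous if and only if $Z$ is totally geodesic, and in that case $\D_Z$ is homogeneous.
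\item[(ii)] The domains $\D_Z$ and $\D_{Z'}$ are biholomorphic if and only if $Z$ and $Z'$ are congruent.
\end{enumerate}
\end{theorem}

Consequently, any answer to Yau's question has to contain the classification of holomorphic isometries from the disk into Siegel upper half-spaces.

We comment on the two main points of the proof. The first is the Einstein equation, which ties a global object, the Bergman kernel, to a local one. The domain $\D_Z$ is a family of balls over $\B^m$, of the type that Piatetski-Shapiro \cite{PS} called a Siegel domain of the third kind. We compute its kernel by a Fourier--Laplace transform in the fibers, following the classical method for tube and Siegel domains \cite{Ko,Gi}. Since $Y$ is pluriharmonic, all frequencies lead to the same weighted Bergman space on the base, with weight $(\det Y)^{1/2}$. The Monge--Amp\`ere measure of $\log u$ along the fibers also sees $Z$ only through $\det Y$. The isometry condition says precisely that $\det Y$ is a power of $\rho$, up to the modulus of a holomorphic function. Neither side of the Einstein equation can therefore distinguish a nonstandard isometry from a totally geodesic one.

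The second point is to detect that the domain is not homogeneous. The scalar curvature is constant, and so is the norm of the curvature tensor (Remark~\ref{rem:norm}). We therefore compute the whole spectrum of the curvature operator of Calabi--Vesentini \cite{CV}, and find the singular values of $dZ$ in it.

In \S\ref{sec:kernel} we compute the Bergman kernel and prove Theorem~\ref{thm:einstein}. In \S\ref{sec:curvature} we compute the curvature and prove Theorem~\ref{thm:torelli}. Theorem~\ref{thm:main} is proved in \S\ref{sec:proof}.

\section{Preliminaries and the Bergman kernel}\label{sec:kernel}

Until \S\ref{subsec:einstein}, $Z:\B^m\to\HH_g$ is an arbitrary holomorphic map. Vectors are columns. We write $\pr(z,w,t)=z$ and $v=\im w$.

\subsection{A bounded realization and the symmetries}\label{subsec:sym}

Set
$$
M=M(z,w,t):=\begin{pmatrix}Z(z)&w\\ w^T&t\end{pmatrix}.
$$
The function $u$ is the Schur complement of $Y$ in $\im M$. Hence
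\begin{equation}\label{eq:schur}
\det\im M=u\det Y,\qquad \D_Z=\{(z,w,t):M\in\HH_{g+1}\}.
\end{equation}

\begin{lemma}\label{lem:bounded}
The domain $\D_Z$ is biholomorphic to a bounded contractible pseudoconvex domain in $\C^{m+g+1}$.
\end{lemma}

\begin{proof}
The functions $t$ and $t+2w_j+Z_{jj}(z)$, $1\leq j\leq g$, have the form $c^TMc$ with $c\in\R^{g+1}\setminus\{0\}$. They therefore take values in the upper half-plane $\HH_1$. Together with $z$ they determine $(z,w,t)$. Their Cayley transforms and $z$ thus define an injective holomorphic map $\D_Z\to\B^m\times\Delta^{g+1}$, which is biholomorphic onto its image.

By \eqref{eq:schur}, the map $(\pr,M)$ identifies $\D_Z$ with the closed submanifold of $\B^m\times\HH_{g+1}$ on which the upper left block equals $Z(z)$. So $\D_Z$ is Stein, and its bounded image is pseudoconvex. Finally,
\begin{equation}\label{eq:leaves}
(z,p,q,t_0)\longmapsto\bigl(z,\ p+Z(z)q,\ t_0+q^TZ(z)q\bigr)
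\end{equation}
is a diffeomorphism from $\B^m\times\R^g\times\R^g\times\HH_1$ onto $\D_Z$. Its inverse is determined by $q=Y^{-1}v$, and $u=\im t_0$. Hence $\D_Z$ is contractible.
\end{proof}

We shall use three kinds of biholomorphisms.

(a) For $\varphi\in\Aut(\B^m)$, the map $(z,w,t)\mapsto(\varphi(z),w,t)$ sends $\D_{Z\circ\varphi}$ onto $\D_Z$.

(b) Let $\gamma=\left(\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right)\in\Sp(2g,\R)$. Through the standard inclusion $\Sp(2g,\R)\subseteq\Sp(2g+2,\R)$, it acts on $\HH_{g+1}$. This action gives the biholomorphism
$$
\D_Z\longrightarrow\D_{\gamma\circ Z},\qquad
(z,w,t)\longmapsto\bigl(z,\ (CZ+D)^{-T}w,\ t-w^T(CZ+D)^{-1}Cw\bigr).
$$

(c) For $p,q\in\R^g$, $c\in\R$ and $\delta>0$, the map
$$
(z,w,t)\longmapsto\bigl(z,\ \delta w+p+Zq,\ \delta^2t+2\delta q^Tw+q^TZq+c\bigr)
$$
multiplies $u$ by $\delta^2$, and so is an automorphism of $\D_Z$. By \eqref{eq:leaves}, these maps carry $(z,0,i)$ to every point of the fiber over $z$.

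In particular, congruent maps give biholomorphic domains.

\subsection{The complex Hessian of $\log u$}

Regard $q=Y^{-1}v$ as an $\R^g$-valued function on $\D_Z$, and introduce the $(1,0)$-forms
$$
\epsilon:=dw-(dZ)q,\qquad \vartheta:=dt-2q^Tdw+q^T(dZ)q .
$$
The coframe $(dz,\epsilon,\vartheta)$ is obtained from $(dz,dw,dt)$ by a triangular matrix with ones on the diagonal. The next formula is familiar from the geometry of the Siegel--Jacobi space (cf.\ \cite{Ya}).

\begin{lemma}\label{lem:hessian}
The form $\omega_u:=-i\partial\bar\partial\log u$ is given by
\begin{equation}\label{eq:omega-u}
\omega_u=\frac{i}{2u}\sum_{j,l}(Y^{-1})_{jl}\,\epsilon_j\wedge\bar\epsilon_l+\frac{i}{4u^2}\,\vartheta\wedge\bar\vartheta .
\end{equation}
In particular, $\omega_u\geq0$.
\end{lemma}

\begin{proof}
We have $du=d\im t-2q^Tdv+q^T(dY)q=\im\vartheta$, so $\partial u=\vartheta/2i$. Similarly $dq=Y^{-1}(dv-(dY)q)=Y^{-1}\im\epsilon$, so
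\begin{equation}\label{eq:dbar-q}
\bar\partial q=\tfrac i2Y^{-1}\bar\epsilon .
\end{equation}
Since $dZ$ is symmetric,
$$
\bar\partial\vartheta=-2\sum_j\bar\partial q_j\wedge\epsilon_j=i\sum_{j,l}(Y^{-1})_{jl}\,\epsilon_j\wedge\bar\epsilon_l .
$$
Thus $-\partial\bar\partial u=\bar\partial\partial u=\frac12\sum(Y^{-1})_{jl}\epsilon_j\wedge\bar\epsilon_l$. Now use $-\partial\bar\partial\log u=-u^{-1}\partial\bar\partial u+u^{-2}\partial u\wedge\bar\partial u$.
\end{proof}

\subsection{The weighted Bergman kernels}

For a domain $G$ and a positive continuous function $\nu$ on it, let $A^2(G,\nu)$ be the space of holomorphic functions that are square integrable against $\nu$ times Lebesgue measure. Its reproducing kernel on the diagonal is
$$
K_{G,\nu}(x)=\sup\{|f(x)|^2:f\in A^2(G,\nu),\ \|f\|\leq1\}.
$$

\begin{proposition}\label{prop:fourier}
Let $\alpha\geq0$, let $\mu$ be a positive continuous function on $\B^m$, and put $\nu=\mu\,(\det Y)^{1/2}$. Then
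\begin{equation}\label{eq:fourier}
K_{\D_Z,\,u^\alpha\mu}
=\frac{\Gamma(\alpha+g+2)}{2(2\pi)^{g+1}\Gamma(\alpha+1)}\cdot
\frac{K_{\B^m,\nu}(z)}{(\det Y)^{1/2}\,u^{\alpha+g+2}} .
\end{equation}
\end{proposition}

\begin{proof}
Write $\zeta=(w,t)=x+iy$ with $x,y\in\R^{g+1}$. The fiber of $\D_Z$ over $z$ is a tube $\R^{g+1}+iC_z$, where $C_z$ is the convex region above a paraboloid. Let $\xi=(\xi',\tau)\in\R^g\times\R$ be the dual variable, let $P=\{\tau>0\}$, and put
$$
H(z,\xi):=\tau^{(\alpha+1+g/2)/2}\exp\Bigl(\frac{i\,\xi'^TZ(z)\xi'}{4\tau}\Bigr),\qquad\xi\in P .
$$
This function is holomorphic in $z$ and has no zeros.

We need two Gaussian integrals. Use $(v,u)$ as coordinates on $C_z$ and complete the square in $v$. This gives
\begin{equation}\label{eq:gauss1}
\int_{C_z}e^{-2\xi\cdot y}u^\alpha\,dy=
\begin{cases}c_1(\det Y)^{1/2}|H(z,\xi)|^{-2},&\tau>0,\\ +\infty,&\tau\leq0,\end{cases}
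\end{equation}
with $c_1=2^{-\alpha-1}(\pi/2)^{g/2}\Gamma(\alpha+1)$. Next put $e_{z,\zeta}(\xi):=H(z,\xi)e^{i\xi\cdot\zeta}$. Integrating first in $\xi'$, we get
\begin{equation}\label{eq:gauss2}
\int_P|e_{z,\zeta}|^2d\xi
=\frac{(2\pi)^{g/2}}{(\det Y)^{1/2}}\int_0^\infty\tau^{\alpha+g+1}e^{-2\tau u}d\tau
=\frac{c_2}{(\det Y)^{1/2}u^{\alpha+g+2}},
\end{equation}
with $c_2=(2\pi)^{g/2}2^{-\alpha-g-2}\Gamma(\alpha+g+2)$.

We use repeatedly that a locally bounded map into a Hilbert space is holomorphic if its pairings with a dense set of vectors are holomorphic. For example, $(z,\zeta)\mapsto e_{z,\zeta}$ is a holomorphic map from $\D_Z$ to $\mathcal L:=L^2(P)$.

Let $\mathcal A$ be the space of holomorphic maps $G:\B^m\to\mathcal L$ with $\|G\|^2:=\int\|G(z)\|_{\mathcal L}^2\,\nu<\infty$. For $G\in\mathcal A$ define the holomorphic function
$$
f_G(z,\zeta):=\int_PG(z)\,e_{z,\zeta}\,d\xi .
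$$
Apply Plancherel's theorem in $x$, and then integrate in $y$ and $z$ using \eqref{eq:gauss1}. The result is
\begin{equation}\label{eq:isometry}
\int_{\D_Z}|f_G|^2u^\alpha\mu=(2\pi)^{g+1}c_1\|G\|^2 .
\end{equation}

{\bf Claim.} Every $f\in A^2(\D_Z,u^\alpha\mu)$ is of the form $f_G$ with $G\in\mathcal A$.

\medskip

{\bf Proof of Claim.} The domain and the weight are invariant under real translations of $\zeta$. Integrating the sub-mean-value inequality over these translations shows that $F(z,\zeta):=f(z,\zeta+\cdot\,)$ lies in $L^2(\R^{g+1})$ and has locally bounded norm. Hence $F$ is a holomorphic map into $L^2(\R^{g+1})$. So is its Fourier transform $\widehat F$, normalized by $F(x)=\int\widehat F(\xi)e^{i\xi\cdot x}d\xi$.

For real $x$ we have $\widehat F(z,\zeta+x)=e^{i\xi\cdot x}\widehat F(z,\zeta)$. Thus, on each bounded set of $\xi$, the holomorphic map $e^{-i\xi\cdot\zeta}\widehat F(z,\zeta)$ is invariant under real translations of $\zeta$. As $C_z$ is connected, this map does not depend on $\zeta$. Call it $\phi(z)$; it is holomorphic in $z$ with values in $L^2$ of any bounded set. By Plancherel's theorem,
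$$
\int_{\D_Z}|f|^2u^\alpha\mu=(2\pi)^{g+1}\int_{\B^m}\int_{\R^{g+1}}|\phi(z)|^2\Bigl(\int_{C_z}e^{-2\xi\cdot y}u^\alpha dy\Bigr)d\xi\,\mu(z)\,dV(z).
$$
By \eqref{eq:gauss1}, $\phi(z)$ vanishes on $\{\tau\leq0\}$ for almost every $z$, hence for every $z$. The same formula shows that $G(z):=\phi(z)/H(z,\cdot\,)$ satisfies $\int\|G(z)\|^2_{\mathcal L}\,\nu<\infty$.

For compact $P'\subseteq P$, the map $G$ is holomorphic with values in $L^2(P')$. Apply the sub-mean-value inequality to it and let $P'$ exhaust $P$. We find that $\|G(z)\|_{\mathcal L}$ is locally bounded, so $G\in\mathcal A$. Fourier inversion gives $f=f_G$. This proves the claim.

\medskip

Expanding $G$ in an orthonormal basis of $\mathcal L$ gives $\|G(z)\|_{\mathcal L}^2\leq K_{\B^m,\nu}(z)\|G\|^2$. Therefore
$$
|f_G(z,\zeta)|^2\leq K_{\B^m,\nu}(z)\,\|e_{z,\zeta}\|^2_{\mathcal L}\,\|G\|^2 .
$$
Equality holds when $G$ is the product of the fixed vector $\overline{e_{z,\zeta}}$ and an extremal function for $K_{\B^m,\nu}(z)$. By the claim and \eqref{eq:isometry}, the kernel of $A^2(\D_Z,u^\alpha\mu)$ is $K_{\B^m,\nu}(z)\|e_{z,\zeta}\|^2/((2\pi)^{g+1}c_1)$. Inserting \eqref{eq:gauss2} gives \eqref{eq:fourier}.
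\end{proof}

\subsection{The Einstein equation}\label{subsec:einstein}

\begin{proof}[Proof of Theorem~\ref{thm:einstein}]
The first assertion is Lemma~\ref{lem:bounded}. Let $k$ be the constant of the isometry. Then $\log\det Y-k\log\rho$ is pluriharmonic on the ball, so
\begin{equation}\label{eq:detY}
\det Y=|e^h|^2\rho^k
\end{equation}
for a holomorphic function $h$.

Recall that for $\ell\geq0$ and holomorphic $h'$, the weight $\nu=|e^{h'}|^2\rho^\ell$ has kernel
\begin{equation}\label{eq:ball}
K_{\B^m,\nu}=\frac{\Gamma(\ell+m+1)}{\pi^m\Gamma(\ell+1)}\cdot\frac1{\nu\,\rho^{m+1}} ;
\end{equation}
multiplication by $e^{h'}$ reduces this to the standard case $h'=0$. Put $K_0=(\rho^{m+1}u^{g+2}\det Y)^{-1}$. For $\lambda\geq0$ we have $K_0^{-\lambda}=u^\alpha\mu$, where $\alpha=\lambda(g+2)$ and $\mu=(\rho^{m+1}\det Y)^\lambda$. By \eqref{eq:detY}, the weight $\nu=\mu(\det Y)^{1/2}$ is of the form required in \eqref{eq:ball}. Proposition~\ref{prop:fourier} now shows that the kernel for the weight $K_0^{-\lambda}$ is a positive constant times
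$$
\frac{1}{\mu\,\rho^{m+1}\,u^{\alpha+g+2}\det Y}=K_0^{1+\lambda}.
$$
This proves the last assertion of the theorem. The case $\lambda=0$ is \eqref{eq:kernel}, with
\begin{equation}\label{eq:constant}
C=\frac{(g+1)!}{2(2\pi)^{g+1}}\cdot\frac{\Gamma(k/2+m+1)}{\pi^m\Gamma(k/2+1)} .
\end{equation}

By \eqref{eq:kernel} and \eqref{eq:detY}, the Bergman form $\omega=i\partial\bar\partial\log K$ is
\begin{equation}\label{eq:bergman}
\omega=a\,\omega_u+b\,\pr^*\omega_{\B^m},\qquad a:=g+2,\quad b:=k+m+1 .
\end{equation}
By Lemma~\ref{lem:hessian}, it is block diagonal in the coframe $(dz,\epsilon,\vartheta)$. Its determinant in the coordinates $(z,w,t)$ is therefore
$$
\frac{b^m}{\rho^{m+1}}\cdot\frac{a^g}{(2u)^g\det Y}\cdot\frac{a}{4u^2}=\frac{b^ma^{g+1}}{2^{g+2}}\,K_0 .
$$
This is a constant multiple of $K$. Hence $\operatorname{Ric}(\omega)=-\omega$.

It remains to prove completeness. By \eqref{eq:schur}, $M^*\omega_{\HH_{g+1}}=\omega_u+k\pr^*\omega_{\B^m}$. Since $\omega_u\geq0$, $a\geq1$ and $b\geq k+1$, we get
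$$
\omega\geq M^*\omega_{\HH_{g+1}}+\pr^*\omega_{\B^m}.
$$
The right side is induced by the closed embedding $(\pr,M)$ into the complete manifold $\B^m\times\HH_{g+1}$. Hence it is complete, and so is $\omega$.
\end{proof}

\begin{remark}
The identities for the weights $K^{-\lambda}$ are the ones required in Berezin's quantization \cite{Be,En}. They are known to hold on bounded homogeneous domains (cf.\ \cite{LM}). Theorems~\ref{thm:einstein} and \ref{thm:torelli} show that even the Einstein equation together with all of these identities does not imply homogeneity.
\end{remark}

\section{The domain determines the isometry}\label{sec:curvature}

In this section $m=1$, $g\geq2$, and $Z:\Delta\to\HH_g$ is an isometry with constant $k$. Thus $\D_Z$ has dimension $n=g+2$, and $a=g+2$, $b=k+2$ in \eqref{eq:bergman}. A dot denotes $d/dz$, and $\|\cdot\|$ is the Hilbert--Schmidt norm of a matrix.

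\subsection{Pointwise invariants of an isometry}\label{subsec:invariants}

Let $\theta_1(z)\geq\cdots\geq\theta_g(z)\geq0$ be the singular values of the matrix
\begin{equation}\label{eq:theta}
\tfrac12(1-|z|^2)\,Y^{-1/2}\dot ZY^{-1/2},
\end{equation}
and put
\begin{equation}\label{eq:beta}
\beta(z):=\frac12\Bigl(k-\sum_j\theta_j(z)^4\Bigr).
\end{equation}
These functions are continuous. Replacing $Z$ by $\gamma\circ Z$ conjugates the matrix $Y^{-1}\dot ZY^{-1}\overline{\dot Z}$, so it does not change them. Replacing $Z$ by $Z\circ\varphi$ composes them with $\varphi$.

To study them at a given point, we may thus assume that the point is $0$ and that $Z(0)=iI$. Consider the Cayley transform
$$
W:=(Z-iI)(Z+iI)^{-1}=\theta z+\sigma z^2+O(z^3).
$$
Here $\theta$ and $\sigma$ are symmetric matrices, and the singular values of $\theta=\dot Z(0)/2i$ are the $\theta_j(0)$. We have $\im Z=(I-W)^{-1}(I-WW^*)(I-W^*)^{-1}$. Hence $\log\det(I-WW^*)-k\log(1-|z|^2)$ is harmonic. Its Taylor series has no purely holomorphic or antiholomorphic terms, so it vanishes. Now use
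\begin{equation}\label{eq:logdet}
-\log\det(I-WW^*)=\|W\|^2+\tfrac12\|WW^*\|^2+O(\|W\|^6)
\end{equation}
and compare the coefficients of $z\bar z$, $z^2\bar z$ and $z^2\bar z^2$. We obtain
\begin{equation}\label{eq:jets}
\|\theta\|^2=k,\qquad \tr(\sigma\bar\theta)=0,\qquad \|\sigma\|^2=\beta(0).
\end{equation}
In these bounded realizations the Christoffel symbols of source and target vanish at the origin. So $\beta$ is a positive constant multiple of the squared norm of the second fundamental form of $Z$.

\begin{lemma}\label{lem:geodesic}
The function $\beta$ is constant if and only if $Z$ is totally geodesic. In that case $k$ of the $\theta_j$ equal $1$ and the others vanish. Any two totally geodesic isometries with the same constant $k$ are congruent, by a congruence that matches any two prescribed points of $\Delta$.
\end{lemma}

\begin{proof}
Chan--Mok \cite{CM2} proved the following: for a holomorphic isometry from the disk into a bounded symmetric domain, the norm of the second fundamental form tends to zero at a general point of the unit circle. So a constant $\beta$ must be zero. This gives the first assertion.

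Suppose that $\beta=0$. Then $\sum\theta_j^2=\sum\theta_j^4=k$. The Schwarz lemma for $W$ gives $\theta_j\leq1$, so each $\theta_j$ is $0$ or $1$. The isotropy group of $iI$ acts by $W\mapsto UWU^T$ with $U$ unitary. By Takagi's factorization we can therefore arrange that $\theta=\diag(I_k,0)$, at whichever point of $\Delta$ was moved to $0$. A totally geodesic map is determined by its $1$-jet at one point, and the last assertion follows.
\end{proof}

\subsection{The spectrum of the curvature operator}

For a K\"ahler form $i\sum h_{j\bar l}\,dz^j\wedge d\bar z^l$, we use the convention
$$
R_{j\bar lp\bar q}=-\partial_p\partial_{\bar q}h_{j\bar l}+\sum h^{r\bar s}\,\partial_ph_{j\bar s}\,\partial_{\bar q}h_{r\bar l}.
$$
Let $\cR$ be the Hermitian endomorphism of $S^2T^{1,0}\subseteq T^{1,0}\otimes T^{1,0}$ determined by
$$
\langle\cR(\xi\otimes\xi),\xi\otimes\xi\rangle=-\tfrac12R(\xi,\bar\xi,\xi,\bar\xi).
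$$
Its eigenvalues are preserved by local holomorphic isometries.

Suppose that $\Phi$ is a potential, in coordinates centered at a point where $(h_{j\bar l})$ is diagonal. Let $\Phi_{p,q}$ be the part of bidegree $(p,q)$ of its Taylor series, and write $\Phi_{2,1}(\xi)=\sum_lP_l(\xi)\bar\xi_l$. At that point,
\begin{equation}\label{eq:R-potential}
\tfrac12\langle\cR(\xi\otimes\xi),\xi\otimes\xi\rangle=\Phi_{2,2}(\xi)-\sum_l\frac{|P_l(\xi)|^2}{h_{l\bar l}} .
\end{equation}

\begin{proposition}\label{prop:spectrum}
At every point of $\D_Z$ over $z\in\Delta$, the operator $\cR$ of the Bergman metric has characteristic polynomial
\begin{equation}\label{eq:charpoly}
\Bigl(T-\frac1a\Bigr)^{\frac{n(n+1)}2-n-1}\Bigl(T+\frac k{2b}\Bigr)
\Bigl[\Bigl(T-\frac1a\Bigr)\Bigl(T-\frac1b\Bigr)-\frac{\beta(z)}{b^2}\Bigr]
\prod_{j=1}^g\Bigl(T-\frac{\theta_j(z)^2}b\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
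The maps (a), (b), (c) of \S\ref{subsec:sym} preserve Bergman metrics. So we may assume that $Z(0)=iI$ and that the point is $(0,0,i)$, where $M=iI$. Write
$$
\widetilde W:=(M-iI)(M+iI)^{-1}=\begin{pmatrix}V&\eta\\ \eta^T&\chi\end{pmatrix}.
$$
At our point $d\widetilde W=dM/2i$, so $(z,\eta,\chi)$ are local coordinates centered there. We have $M+iI=2i(I-\widetilde W)^{-1}$ and $Z+iI=2i(I-W)^{-1}$. Taking the upper left block of the first identity gives
$$
V=W(z)-\frac{\eta\eta^T}{1-\chi}.
$$
By \eqref{eq:schur} and \eqref{eq:bergman}, a local potential of $\omega$ is
$$
\Phi=-a\log\det(I-\widetilde W\widetilde W^*)+a\log\det(I-WW^*)-b\log(1-|z|^2).
$$

We expand $\Phi$ by \eqref{eq:logdet}. The quadratic terms of that formula contribute $a$ times
$$
\|\widetilde W\|^2-\|W\|^2=2|\eta|^2+|\chi|^2-2\re\frac{\eta^T\overline W\eta}{1-\chi}+\frac{|\eta|^4}{|1-\chi|^2}.
$$
In the quartic terms only the linear part $L$ of $\widetilde W$ matters. We have
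$$
L=\begin{pmatrix}z\theta&\eta\\ \eta^T&\chi\end{pmatrix},\qquad
LL^*=\begin{pmatrix}|z|^2\theta\bar\theta+\eta\eta^*&z\theta\bar\eta+\bar\chi\eta\\ (z\theta\bar\eta+\bar\chi\eta)^*&|\eta|^2+|\chi|^2\end{pmatrix}.
$$
So these terms contribute $a/2$ times
$$
\|LL^*\|^2-|z|^4\|\theta\bar\theta\|^2
=2|\eta|^4+4|\eta|^2|\chi|^2+|\chi|^4+4|z|^2|\bar\theta\eta|^2+4\re\bigl(z\chi\,\overline{\eta^T\bar\theta\eta}\bigr).
$$
Collecting terms, we find
\begin{align*}
\Phi_{1,1}&=b|z|^2+a\bigl(2|\eta|^2+|\chi|^2\bigr),\qquad
\Phi_{2,1}=-a\,\bar z\,\eta^T\bar\theta\eta,\\
\Phi_{2,2}&=\frac b2|z|^4+\frac a2\bigl(2|\eta|^2+|\chi|^2\bigr)^2+2a|z|^2|\bar\theta\eta|^2
+2a\re\bigl(z\chi\,\overline{\eta^T\bar\theta\eta}\bigr)-2a\re\bigl(z^2\,\overline{\eta^T\bar\sigma\eta}\bigr).
\end{align*}
Pass to the unitary coordinates $x=\sqrt b\,z$, $e=\sqrt{2a}\,\eta$, $y=\sqrt a\,\chi$. For $\xi=(x,e,y)$, formula \eqref{eq:R-potential} becomes
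\begin{equation}\label{eq:quartic}
\begin{aligned}
\langle\cR(\xi\otimes\xi),\xi\otimes\xi\rangle
={}&\frac{|x|^4}b+\frac{(|e|^2+|y|^2)^2}a+\frac2b|x|^2|\bar\theta e|^2-\frac{|e^T\bar\theta e|^2}{2b}\\
&+\frac2{\sqrt{ab}}\re\bigl(xy\,\overline{e^T\bar\theta e}\bigr)-\frac2b\re\bigl(x^2\,\overline{e^T\bar\sigma e}\bigr).
\end{aligned}
\end{equation}

The components of $\xi\otimes\xi$ in an orthogonal decomposition of $S^2T^{1,0}$ are
$$
x^2,\qquad\sqrt2\,xe,\qquad\sqrt2\,xy,\qquad ee^T,\qquad\sqrt2\,ye,\qquad y^2 .
$$
By \eqref{eq:jets}, there are orthonormal symmetric matrices $\hat\theta,\hat\sigma$ with $\theta=\sqrt k\,\hat\theta$ and $\sigma=\sqrt\beta\,\hat\sigma$. (If $\sigma=0$, take any unit $\hat\sigma$ orthogonal to $\theta$; one exists because $g\geq2$.) Let $c_\theta$ and $c_\sigma$ be the components of $ee^T$ along them. Then $e^T\bar\theta e=\sqrt k\,c_\theta$ and $e^T\bar\sigma e=\sqrt\beta\,c_\sigma$. By \eqref{eq:quartic}, $\cR$ is the orthogonal sum of the following blocks.

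On the component $\sqrt2\,xe$ it is $\theta\bar\theta/b$, with eigenvalues $\theta_j^2/b$. On the pairs $(\sqrt2\,xy,c_\theta)$ and $(x^2,c_\sigma)$ it is, respectively,
$$
\begin{pmatrix}0&\sqrt{k/(2ab)}\\ \sqrt{k/(2ab)}&\frac1a-\frac k{2b}\end{pmatrix}
\qquad\hbox{and}\qquad
\begin{pmatrix}1/b&-\sqrt\beta/b\\ -\sqrt\beta/b&1/a\end{pmatrix}.
$$
The first matrix has eigenvalues $1/a$ and $-k/(2b)$. The second gives the quadratic factor in \eqref{eq:charpoly}. On all remaining components $\cR$ is multiplication by $1/a$. This proves \eqref{eq:charpoly}.
\end{proof}

\begin{remark}\label{rem:norm}
From \eqref{eq:charpoly} and $\sum\theta_j^2=k$ one finds $\tr\cR=n/2$, in agreement with the Einstein equation. The point $z$ enters $\tr\cR^2$ only through $\sum\theta_j^4+2\beta=k$. Hence the norm of the curvature tensor is constant for every isometry $Z$.
\end{remark}

\begin{lemma}\label{lem:nonconstant}
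If the spectrum of $\cR$ is constant on $\D_Z$, then all the $\theta_j$, and hence $\beta$, are constant on $\Delta$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:spectrum}, each of the continuous functions $\theta_j^2/b$ takes its values in a finite set.
\end{proof}

\subsection{Biholomorphisms preserve the fibration}

\begin{proposition}\label{prop:torelli}
Let $Z,Z':\Delta\to\HH_g$ be isometries, and assume that the function $\beta$ of $Z$ is not constant. If $F:\D_Z\to\D_{Z'}$ is biholomorphic, then $Z$ and $Z'$ are congruent, and $F$ is a composition of maps of types {\rm(a)}, {\rm(b)}, {\rm(c)} and their inverses.
\end{proposition}

\begin{proof}
Primes refer to $Z'$. The map $F$ is an isometry of the Bergman metrics. We compose it successively with maps of the three types, replacing $Z$ and $Z'$ by congruent maps, until it becomes the identity.

\emph{Step 1: $F$ preserves the fibers.} By Lemma~\ref{lem:nonconstant}, $I:=\tr\cR^j$ is nonconstant for some $j$. This function is real-valued, real analytic, and constant on the fibers of $\pr$. The same holds for $I':=\tr\cR'^j$, and $I=I'\circ F$. The fibers are complex hypersurfaces, so $\ker\partial I=\ker d\pr$ on the dense open set where $dI\neq0$, and likewise for $I'$. Hence $dF$ maps $\ker d\pr$ onto $\ker d\pr'$ on a dense set, and so everywhere. As the fibers are connected, $F$ covers an automorphism of $\Delta$. Using (a) and (b), we may assume that $F$ covers the identity and that $Z(0)=Z'(0)=iI$.

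By \eqref{eq:omega-u} and \eqref{eq:bergman}, the orthogonal complement of the fibers is $\{\epsilon=0,\ \vartheta=0\}$. So the horizontal lift of $\partial/\partial z$ is
$$
X=\frac\partial{\partial z}+\sum_j(\dot Zq)_j\frac\partial{\partial w_j}+(q^T\dot Zq)\frac\partial{\partial t},\qquad q=Y^{-1}v .
$$
Since $F$ is an isometry over the identity, $F_*X=X'$.

\emph{Step 2: the map of the central fiber fixes the point at infinity.} The two domains have the same fiber over $0$, namely $\mathcal B=\{\im t>|v|^2\}$. In the coordinates $w$ and $\tilde t=t+\frac i2w^Tw$, it is the Siegel realization $\{\im\tilde t>\frac12|w|^2\}$ of $\B^{g+1}$. The closed ball corresponds to $\overline{\mathcal B}\cup\{\infty\}$. The restriction $F_0$ of $F$ to $\mathcal B$ is an automorphism of the ball, so it extends to a homeomorphism of the closed ball.

Consider the $(1,0)$-vectors $\xi$ tangent to $\mathcal B$ for which $\bar\partial_{\bar\xi}X=0$. Since $F$ is holomorphic and $F_*X=X'$, the map $F_0$ carries this distribution to the corresponding one for $X'$. By \eqref{eq:dbar-q} and the formula for $X$, the condition on $\xi$ reads $\dot Z(0)\,\overline{dw(\xi)}=0$. That is,
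$$
dw(\xi)\in N:=\overline{\ker\dot Z(0)} .
$$
Here the bar denotes complex conjugation, and $N\neq\C^g$ because $k>0$. The leaves of this distribution are the sets $\mathcal B\cap\{w\in w_0+N\}$. There are at least two of them, and the closures of two distinct leaves in the closed ball meet exactly in $\infty$. The same is true for $X'$. Therefore $F_0(\infty)=\infty$.

\emph{Step 3: normalization on the central fiber.} The maps of types (b) and (c) permute the lines $\{w=\mathrm{const}\}$ in each fiber. So those that map $\mathcal B$ to itself fix $\infty$. Using (c), we may assume that $F_0$ also fixes $o=(0,i)$. An automorphism of $\mathcal B$ that fixes $o$ and $\infty$ has the form $(w,\tilde t)\mapsto(Uw,\tilde t)$ with $U$ unitary.

Write the matrix $U$ belonging to $F_0$ as $A+iB$ with $A,B$ real. Then $\gamma=\left(\begin{smallmatrix}A&B\\ -B&A\end{smallmatrix}\right)\in\Sp(2g,\R)$ fixes $iI$. The associated map of type (b) acts on $\mathcal B$, fixes $o$ and $\infty$, and sends $w$ to $Uw$. It therefore agrees with $F_0$ on $\mathcal B$. After replacing $Z'$ by $\gamma^{-1}\circ Z'$, we may assume that $F_0$ is the identity. The resulting map $F$ still covers the identity of $\Delta$, so we still have $F_*X=X'$.

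\emph{Step 4: conclusion.} The integral curves of $X$ are the holomorphic curves obtained by fixing $p,q,t_0$ in \eqref{eq:leaves}. The map $F$ sends each of them to the integral curve of $X'$ through the same point of $\mathcal B$. Hence
$$
F\bigl(z,\ p+Zq,\ t_0+q^TZq\bigr)=\bigl(z,\ p+Z'q,\ t_0+q^TZ'q\bigr).
$$
For fixed $z$, the real-linear map $p+Z(z)q\mapsto p+Z'(z)q$ of $\C^g$ is thus holomorphic, and so complex-linear. It is the identity on $\R^g$, so it is the identity. Therefore $Z=Z'$ and $F$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
(i) Suppose that the metric splits near some point as a K\"ahler product with factors of dimensions $n_1,n_2\geq1$. Then $\cR$ vanishes on the mixed part of $S^2T^{1,0}$, which has dimension $n_1n_2\geq n-1=g+1$. On the other hand, at most $g-1$ of the $\theta_j$ vanish, and $0$ is at most a simple root of the quadratic factor in \eqref{eq:charpoly}. So $\dim\ker\cR\leq g$, a contradiction.

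If the metric is locally homogeneous, then $Z$ is totally geodesic by Lemmas~\ref{lem:nonconstant} and \ref{lem:geodesic}. Conversely, let $Z$ be totally geodesic. By Lemma~\ref{lem:geodesic}, the congruences of $Z$ with itself act transitively on $\Delta$. They lift to automorphisms of $\D_Z$ by (a) and (b), and the maps (c) account for transitivity on the fibers. So $\D_Z$ is homogeneous.

(ii) Congruent isometries give biholomorphic domains by \S\ref{subsec:sym}. Conversely, suppose that $\D_Z$ and $\D_{Z'}$ are biholomorphic. If one of the two isometries is not totally geodesic, apply Lemma~\ref{lem:geodesic} and Proposition~\ref{prop:torelli}. If both are totally geodesic, then Lemma~\ref{lem:geodesic} and \eqref{eq:charpoly} give $\dim\ker\cR=g-k$. Hence $k=k'$, and Lemma~\ref{lem:geodesic} applies again.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
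Let $n\geq4$ and $g=n-2$. Suppose that $Z:\Delta\to\HH_g$ is an isometry for which some $\theta_j$ is nonconstant. By Theorem~\ref{thm:einstein}, Theorem~\ref{thm:torelli}(i) and Lemma~\ref{lem:nonconstant}, the bounded realization of $\D_Z$ has all the properties listed in the first part of the theorem. It remains to exhibit suitable isometries.

(i) We use Mok's $g$-th root map \cite{Mok2012}. Let $S=\{s\in\C:0<\arg s<\pi/g\}$. We identify $S$ with $\Delta$ by $s\mapsto s^g$ followed by the Cayley transform, so that
$$
\frac{|dz|}{1-|z|^2}=\frac{g|s|^{g-1}|ds|}{2\im(s^g)} .
$$
Put
$$
Z(s)=\diag\bigl(s,\ e^{i\pi/g}s,\ \ldots,\ e^{i\pi(g-1)/g}s\bigr)\in\HH_g .
$$
The identity $\prod_{j=0}^{g-1}\sin(\psi+\pi j/g)=2^{1-g}\sin g\psi$ gives $\det Y=2^{1-g}\im(s^g)$. So $Z$ is an isometry with $k=1$. With $\psi=\arg s$, the singular values of \eqref{eq:theta} are
$$
\frac{\sin g\psi}{g\sin(\psi+\pi j/g)},\qquad 0\leq j\leq g-1 .
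$$
The one with $j=0$ takes every value in $(0,1)$. Hence the $\theta_j$ are not all constant.

In the coordinates $(s,w,t)$ the matrix $M$ is linear, and $\im Z(s)>0$ holds exactly for $s\in S$. So $\D_Z$ becomes the convex domain $\{\im M>0\}\subseteq\C^n$. By \eqref{eq:kernel} and the transformation rule, its Bergman kernel on the diagonal is a constant multiple of
$$
\frac{|s|^{2g-2}}{(\im s^g)^3\,u^{g+2}} .
$$
This function is rational, and hence so is its polarization. For $g=2$ the domain is \eqref{eq:example}, and \eqref{eq:constant} gives the constant in \eqref{eq:example-kernel}.

(ii) For $c>0$ and $z\in\Delta$, the number $c+i(1-z^2)$ lies in the upper half-plane. Let $s=s(z)$ be its square root in the first quadrant, and put
$$
Z_c(z)=\begin{pmatrix}s&z\\ z&is\end{pmatrix}.
$$
(These maps are slices of the known irrational isometry from $\B^2$ into the three-dimensional type IV domain; cf.\ \cite{XY,UWZ,ChY}.) We have $\im s>0$ and
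$$
\det\im Z_c=\tfrac12\im(s^2)-(\im z)^2=\tfrac12(1-|z|^2).
$$
So $Z_c$ is an isometry into $\HH_2$ with $k=1$. From $\dot s=-iz/s$ we get
$$
\det\dot Z_c=-\frac{c+i}{s^2}=-\frac1{1-\bar d^{\,2}z^2},\qquad\hbox{where }\ \bar d^{\,2}=\frac i{c+i}.
$$
As $c$ ranges over $(0,\infty)$, $|d|$ takes every value in $(0,1)$. Since $\theta_1^2+\theta_2^2=1$, the function $\beta$ of $Z_c$ is
$$
\beta=\theta_1^2\theta_2^2=\frac{(1-|z|^2)^4\,|\det\dot Z_c|^2}{16(\det\im Z_c)^2}
=\frac{(1-|z|^2)^2}{4\,|1-\bar dz|^2\,|1+\bar dz|^2}.
$$

Any two distinct points $d_1,d_2\in\Delta$ are carried to $d,-d$ by some $\varphi\in\Aut(\Delta)$, for a suitable $c$. The quantity $(1-|d|^2)(1-|z|^2)/|1-\bar dz|^2$ is unchanged when an automorphism is applied to both $d$ and $z$. Hence the function $\beta$ of $Z_c\circ\varphi$ is a positive constant multiple of
$$
\beta_{d_1,d_2}(z):=\frac{(1-|z|^2)^2}{|1-\bar d_1z|^2\,|1-\bar d_2z|^2}.
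$$

Now let $E\subseteq\Delta$ have $2r$ points, where $r=\lfloor g/2\rfloor=\lfloor n/2\rfloor-1$. Divide $E$ into pairs $\{d_{l,1},d_{l,2}\}$, $1\leq l\leq r$. Let $Z_E:\Delta\to\HH_g$ be the block diagonal map formed from the $r$ corresponding isometries, with an additional constant entry $i$ if $g$ is odd. It is an isometry with $k=r$. By \eqref{eq:beta}, its function $\beta$ is
\begin{equation}\label{eq:beta-E}
\beta_E=\sum_{l=1}^rC_l\,\beta_{d_{l,1},d_{l,2}},\qquad C_l>0 .
\end{equation}
This function is positive and tends to zero at the unit circle, so it is not constant. Let $\Omega_E$ be the bounded realization of $\D_{Z_E}$.

A function of the form \eqref{eq:beta-E} determines $E$. Indeed, replace $\bar z$ by an independent variable and give that variable a general value. The result is a rational function of $z$. Since the points of $E$ are distinct, its poles on the Riemann sphere are exactly the points $1/\bar d$ with $d\in E$.

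Suppose that $\Omega_E$ and $\Omega_{E'}$ are biholomorphic. Proposition~\ref{prop:torelli} gives $\beta_{E'}=\beta_E\circ\varphi$ for some $\varphi\in\Aut(\Delta)$. The function $\beta_E\circ\varphi$ has the form \eqref{eq:beta-E} for the set $\varphi^{-1}(E)$. Hence $E'=\varphi^{-1}(E)$. The sets of $2r$ points, modulo $\Aut(\Delta)$, depend on $4r-3=4\lfloor n/2\rfloor-7$ real parameters. This completes the proof.
\end{proof}

\begin{remark}
The theorem of Chan--Mok enters only through Lemma~\ref{lem:geodesic}, which is not needed for Theorem~\ref{thm:main}. By Proposition~\ref{prop:torelli} and the argument just given, every automorphism of $\Omega_E$ induces an automorphism of $\Delta$ that preserves $E$. The orbits of $\Aut(\Omega_E)$ are therefore finite unions of fibers, and have real codimension two.
\end{remark}

\begin{remark}
The diagonal examples in (i) exist because componentwise rigidity fails for the disk. For $m\geq2$, each nonconstant block of a block diagonal isometry $\B^m\to\HH_g$ is an isometry by \cite{Xiao,YZ}, so no diagonal isometry exists. Theorem~\ref{thm:einstein} still applies to any isometry from $\B^m$ into an irreducible classical domain, after a totally geodesic embedding of that domain into a Siegel upper half-space.
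\end{remark}

\begin{remark}
We do not settle Conjecture~\ref{conj} for $n=2$ or $n=3$. In dimension three our construction requires $m=g=1$ and gives only $\HH_2$. In dimension four, the totally geodesic map $\zeta\mapsto\diag(\zeta,i)$ on $\HH_1$ gives Piatetski-Shapiro's non-symmetric homogeneous domain \cite{PS}. The domain \eqref{eq:example} is obtained from it by replacing this map with Mok's square-root map.
\end{remark}

\end{document}
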